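\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\SR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dw}{\operatorname{Diff}^{r}_{\omega}(M)}
\newcommand{\gw}{\mathcal{F}^{1+\alpha}_{\omega}(M)}

\begin{document}

\title[Symplectic Hyperbolicity beyond $C^1$]{Hyperbolicity of Symplectic Diffeomorphisms beyond the $C^1$ Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

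\begin{abstract}
Newhouse showed that a symplectic diffeomorphism which is not Anosov acquires a quasi-elliptic periodic point, in any prescribed open set, after a $C^1$-small perturbation. We obtain this conclusion, for $C^2$ maps in every dimension, with perturbations that are small in $C^{1+\alpha}$, where $\alpha>0$ depends only on the dimension. The $C^{1+\alpha}$ stability conjecture for smooth symplectic diffeomorphisms follows.
\end{abstract}

\maketitle

\section{Introduction and Statement of the Results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $d=2n\geq2$. We fix $2\leq r\leq\infty$ and write $\dw$ for the set of $C^r$ diffeomorphisms that preserve $\omega$. This set will carry the $C^{1+\alpha}$ topology, where
$$\alpha=\frac{1}{4000\,d^2}.$$

A diffeomorphism is \emph{structurally stable} if it is topologically conjugate to all nearby ones. The stability conjecture of Palis and Smale \cite{PS} predicts that this forces hyperbolicity. There is one conjecture for each topology, and a finer topology gives a stronger statement, since fewer perturbations are allowed. Ma\~n\'e \cite{M2} settled the $C^1$ case. Aoki \cite{Ao} and Hayashi \cite{H}, after \cite{M1}, showed that Axiom A already follows when the periodic points are $C^1$-robustly hyperbolic.

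For conservative systems the expected conclusion is the Anosov property. Newhouse \cite{N} obtained it for symplectic diffeomorphisms, and his theorem was refined in \cite{HT,SX}. Arbieto and Catalan \cite{AC} obtained it for volume preserving diffeomorphisms, and Contreras and Mazzucchelli \cite{CM} for geodesic flows of surfaces. In all these works the perturbations of the dynamics are only $C^1$-small.

The restriction comes from two tools: the lemma of Franks \cite{F}, which is false in the $C^2$ topology \cite{PuS}, and the closing lemma \cite{PR}. See \cite{Pu} for a discussion of the conjecture in finer topologies. Elliptic points can be created by smooth perturbations once a homoclinic tangency is available \cite{N,D}, but we know of no earlier version of Newhouse's theorem in a topology finer than $C^1$, even on surfaces. This article provides one.

A compact invariant set $\Lambda$ is \emph{hyperbolic} if $T_\Lambda M$ is the sum of two invariant subbundles, one uniformly contracted and the other uniformly expanded. The map is \emph{Anosov} when $M$ is such a set. We call a point $p$ of minimal period $\tau$ \emph{quasi-elliptic} if $Df^\tau(p)$ has a simple non-real eigenvalue of modulus one. On a surface this means elliptic. Our main result reads as follows.

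\begin{theorem}\label{main}
Let $f\in\dw$ be non-Anosov and let $U\subset M$ be open and non-empty. Then there are $C^\infty$ Hamiltonian diffeomorphisms $h$, arbitrarily $C^{1+\alpha}$-close to the identity, such that $h\circ f$ has a quasi-elliptic periodic point in $U$.
\end{theorem}

Let $\gw$ be the interior, in $\dw$, of the set of maps whose periodic points are all hyperbolic.

\begin{corollary}\label{c.stab}
For $f\in\dw$ the following are equivalent: $f$ is Anosov; $f\in\gw$; $f$ is $C^{1+\alpha}$ structurally stable within $\dw$.
\end{corollary}

The closure $\mathcal D$ of $\dw$ among the $C^{1+\alpha}$ diffeomorphisms is a Baire space.

\begin{corollary}\label{c.gen}
A generic element of $\mathcal D$ is Anosov or has a dense set of quasi-elliptic periodic points.
\end{corollary}

Berger and Turaev \cite{BT} proved that positive metric entropy is $C^1$-dense on surfaces. Their main theorem now gives more.

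\begin{corollary}\label{c.ent}
If $d=2$, positive metric entropy is $C^{1+\alpha}$-dense among the $C^\infty$ area preserving diffeomorphisms.
\end{corollary}

The exponent $\alpha$ is not optimized, and the method does not reach the $C^2$ topology. It also needs $f$ to be smoother than the topology in which it is perturbed.

We keep the scheme that Arbieto and Catalan, following Ma\~n\'e, use in \cite{AC}. Pieces of orbits are glued into a periodic orbit which is barely hyperbolic, a Franks-type lemma destroys its hyperbolicity, and recurrence together with a closing lemma carries hyperbolicity from the periodic points to all of $M$. Each step has to be redone with polynomial bounds. The main new point is that our Franks-type lemma does not keep the periodic orbit in place. The perturbation is built around an unknown orbit, and the two are found together by Brouwer's theorem. Hence the distances between the points of the orbit play no role. The published closing lemmas in finer topologies concern surfaces \cite{AI,CPZ,EH} or special classes of maps \cite{CS,GS,XZ}, so we also prove the one that we need.

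Several ideas are borrowed. Rotating a non-hyperbolic cocycle to make it elliptic is familiar from \cite{J,ABY}. Small functions with prescribed derivatives on a given set appear in \cite{Al}. Lyapunov quadratic forms are used as in \cite{L}, and the search for orbits of polynomial length is in the spirit of \cite{BQ}. The use of the two-point motion, and of a Hardy-type inequality for it, comes from the theory of mixing by random flows \cite{DKK,BCG,NS}.

The Franks-type lemma is in section 2. Section 3 shows that weakly hyperbolic periodic points yield quasi-elliptic ones. Section 4 contains the closing lemma. The theorem is proved in section 5 and the corollaries in section 6. Two combinatorial lemmas are left to the appendix.

\section{A H\"older Franks-type Lemma}

Put $\beta=1/200$. We fix a finite atlas of Darboux charts with convex images, each extending to a neighborhood of the closure of its domain, and compute norms of maps in it. The symplectic diffeomorphisms $g$ below have $C^{1+\beta}$ norm less than a fixed bound. The letter $C$ denotes constants that may depend on this bound and on $M$.

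On $\R^d$ and $(\R^d)^T$ we write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the Euclidean norm, and likewise for operators. Thus a ball $B(z,\rho)\subset\R^d$ is a cube. Let $J(z',z'')=(-z'',z')$, where $z',z''\in\R^n$, so that $\omega(a,b)=\langle Ja,b\rangle$.

\begin{lemma}\label{l.gen}
Let $H$ be compactly supported in a chart, with $\|H\|_{C^2}\leq\eps$ and $\|H\|_{C^3}\leq\eps/\rho$, where $\rho\leq1$ and $\eps$ is small. Then
$$h\big(z-\tfrac12J\nabla H(z)\big)=z+\tfrac12J\nabla H(z)$$
defines a Hamiltonian diffeomorphism, equal to the identity off the support of $H$. Moreover $\|h-\id\|_{C^{1+s}}\leq C\eps\rho^{-s}$ for $0\leq s\leq1$.
\end{lemma}

\begin{proof}
The maps $\id\pm\frac12J\nabla H$ are diffeomorphisms. The derivative of $h$ is the Cayley transform $(I+\frac12JD^2H)(I-\frac12JD^2H)^{-1}$, which is symplectic. The functions $tH$ give a symplectic isotopy with compact support in a convex chart, and such an isotopy is Hamiltonian. The bound is clear for $s=0,1$ and follows in general by interpolation.
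\end{proof}

\begin{remark}\label{r.lin}
Taking for $H$ a quadratic form times a fixed bump, we realize any small symplectic change of $Dg^\tau(p)$, at a given point $p$ of minimal period $\tau$, by a $C^\infty$-small perturbation.
\end{remark}

A \emph{closed $\sigma$-pseudo-orbit of length $T$} is a sequence $(x_k)_{k\in\Z/T\Z}$ such that $\dist(g(x_{k-1}),x_k)\leq\sigma$. We put coordinates along it as follows. Let $\lambda>0$ be such that every ball of radius $\lambda$ in $M$ lies in a chart. Join $k$ and $l$ when $\dist(x_k,x_l)\leq\lambda/2T$, and call the connected components \emph{clusters}. For each cluster choose one chart containing its $\lambda/2$-neighborhood. There is a constant $c_0>0$ such that the cubes $B(x_k,c_0/T)$ of different clusters are disjoint in $M$. Inside these cubes Lemma \ref{l.gen} can be applied to each cluster separately.

For small $\sigma$ and $v$ we write, in these charts,
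\begin{equation}\label{e.taylor}
g(x_{k-1}+v)=x_k+A_kv+e_k(v),\qquad A_k=Dg(x_{k-1}).
\end{equation}
For $v=(v_k)\in(\R^d)^T$ we set
$$(Lv)_k=v_k-A_kv_{k-1},\qquad e(v)_k=e_k(v_{k-1}).$$
The points $y_k=x_k+v_k$ have the jumps $y_k-g(y_{k-1})=(Lv-e(v))_k$. We denote by $\wt L$ the operator on $(\mathbb C^d)^T$ obtained from $L$ when $A_0$ is replaced by $-\ii A_0$.

\begin{lemma}\label{l.sym}
If $L$ is invertible and $W=L^{-1}-\frac12I$, then $WJ$ is symmetric. If $\wt L$ is invertible, then $(\wt L^{-1}-\frac12I)J$ is Hermitian.
\end{lemma}

\begin{proof}
Let $c=Lv$ and $w=Wc$. Then
\begin{equation}\label{e.mid}
v_k=w_k+\tfrac12c_k,\qquad A_kv_{k-1}=w_k-\tfrac12c_k .
\end{equation}
For a second triple $v',c',w'$, since $A_k$ is symplectic,
$$\langle Jv_k,v'_k\rangle-\langle Jv_{k-1},v'_{k-1}\rangle=\langle Jw_k,c'_k\rangle+\langle Jc_k,w'_k\rangle .$$
The sum over $k$ vanishes. With $c=Ju$ and $c'=Ju'$, this says $\langle WJu,u'\rangle=\langle u,WJu'\rangle$. The same computation applies to $\wt L$, because $-\ii A_0$ preserves the sesquilinear form $\langle J\cdot,\cdot\rangle$.
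\end{proof}

The next lemma replaces that of Franks. We put $D=d(d+3)/2$.

\begin{lemma}\label{l.franks}
Fix $C_1\geq1$ and let $K$ be large. Let $(x_k)$ be a closed $C_1K^{-804}$-pseudo-orbit of $g$, of length $T\leq K^{805D}$, such that
$$|L^{-1}|\leq C_1K^3\qquad\text{and}\qquad K/C_1\leq\|\wt L^{-1}\|\leq C_1K^2 .$$
Then there are a smooth Hamiltonian diffeomorphism $h$ with $\|h-\id\|_{C^{1+\alpha}}\leq K^{-1/5}$ and a fixed point $y$ of $(h\circ g)^T$, with $\dist(y,x_0)\leq1/K$, at which $D(h\circ g)^T$ has the eigenvalue $\ii$.
\end{lemma}

\begin{proof}
Here $C$ may depend on $C_1$. Let $\mathcal B=\{v\in(\R^d)^T:|v|\leq K^{-800}\}$. For $v\in\mathcal B$ put $y_k=x_k+v_k$ and $z_k(v)=\frac12(y_k+g(y_{k-1}))$. Since $800\beta=4$,
$$|Dg(y_{k-1})-A_k|\leq CK^{-4},\qquad |e(v)|\leq CK^{-804}.$$

\emph{The angle.} Let $\wt L_v$ be the operator $\wt L$ formed with the matrices $Dg(y_{k-1})$. It is invertible, and $\|\wt L_v^{-1}-\wt L^{-1}\|\leq C$. By Lemma \ref{l.sym}, $G_v=(\wt L_v^{-1}-\frac12I)J$ is Hermitian. The largest or the smallest eigenvalue of $G_0$ has modulus at least $K/C$. Let $\nu(v)$ be the corresponding extreme eigenvalue of $G_v$. Then $\theta(v)=1/\nu(v)$ is real and continuous on $\mathcal B$, and $|\theta(v)|\leq C/K$.

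\emph{The generating function.} Put $\rho=K^{-2415D}$, so that $\rho\leq T^{-3}$. Let $X_v\subset\R$ be the set of all coordinates of all the points $z_k(v)$. It has at most $dT$ elements. Define $\varphi_v$ by $\varphi_v(0)=\varphi_v'(0)=0$ and by letting $\varphi_v''$ be the convolution of
$$t\mapsto\min\{1,(2-\dist(t,X_v)/\rho)_+\}$$
with a fixed mollifier supported in $[-\rho,\rho]$. Then
$$\varphi_v''=1\text{ on }X_v,\qquad 0\leq\varphi_v''\leq1,\qquad|\varphi_v'''|\leq1/\rho,\qquad|\varphi_v'|\leq4dT\rho .$$
For each cluster take a function $\chi$ equal to $1$ within $c_0/4T$ of its points, supported within $c_0/T$ of them, and with $|D^j\chi|\leq CT^j$ for $j\leq3$. In the chart of the cluster set
$$H_v(z)=\chi(z)\big(\varphi_v(z^1)+\dots+\varphi_v(z^d)\big).$$
As $T^3\rho\leq1$, we have $\|H_v\|_{C^2}\leq C$ and $\|H_v\|_{C^3}\leq C/\rho$. Moreover
$$D^2H_v(z_k(v))=I,\qquad|\nabla H_v(z_k(v))|\leq4dT\rho\leq K^{-804}.$$

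\emph{The fixed point.} Let $c(v)_k=\theta(v)J\nabla H_v(z_k(v))$. The map $v\mapsto L^{-1}(e(v)+c(v))$ is continuous on $\mathcal B$, and its values have norm at most $CK^{-801}$. By Brouwer's theorem it has a fixed point $v$. Let $h$ be generated by $\theta H_v$, where $\theta=\theta(v)$. Since $2415D\alpha<0.76$, Lemma \ref{l.gen} gives
$$\|h-\id\|_{C^{1+\alpha}}\leq CK^{-1}\rho^{-\alpha}\leq K^{-1/5}.$$
The equation $y_k-g(y_{k-1})=c(v)_k$ means that $h(g(y_{k-1}))=y_k$. At each point $g(y_{k-1})$ we have $Dh=(I+\frac\theta2J)(I-\frac\theta2J)^{-1}$.

Finally take $u\neq0$ with $G_vu=\nu(v)u$. Put $w=\nu(v)u$ and $V=\wt L_v^{-1}Ju$. Then $Ju=\theta Jw$, and \eqref{e.mid} gives $V_k=Dh\cdot Dg(y_{k-1})V_{k-1}$, with an extra factor $-\ii$ when $k=0$. So $V_0\neq0$ and $D(h\circ g)^T(y_0)V_0=\ii V_0$.
\end{proof}

\section{Weakly Hyperbolic Periodic Orbits}

Let $p$ be a hyperbolic periodic point of $g$, and let $p_k=g^k(p)$. Using a Riemannian norm $\|\cdot\|$, consider the square summable sequences $v_k\in T_{p_k}M$, $k\in\Z$. The operator $(\mathcal Lv)_k=v_k-Dg\,v_{k-1}$ is invertible on this space. We measure the weakness of $p$ by
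$$K(p)=\|\mathcal L^{-1}\|.$$
This section is devoted to the following statement, in which the period of $p$ is arbitrary.

\begin{proposition}\label{p.weak}
For every $\eta>0$ there is $K_0$, depending only on $\eta$, $M$ and the bound on $\|g\|_{C^{1+\beta}}$, with the following property. If $K(p)\geq K_0$, there is a smooth Hamiltonian diffeomorphism $h$ with $\|h-\id\|_{C^{1+\alpha}}<\eta$ such that $h\circ g$ has a quasi-elliptic periodic point within $\eta$ of $p$.
\end{proposition}

Write $K=K(p)$. Let $v=v^s+v^u\in T_{p_k}M$ be split into stable and unstable parts. The preimage under $\mathcal L$ of the sequence whose only non-zero term is $v$ equals $Dg^jv^s$ at time $k+j$, for $j\geq0$, and $-Dg^{-j}v^u$ at time $k-j$, for $j\geq1$. Hence
\begin{equation}\label{e.green}
\sum_{j\geq0}\|Dg^jv^s\|^2+\sum_{j\geq1}\|Dg^{-j}v^u\|^2\leq K^2\|v\|^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p.weak}]
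We cut the orbit down to a pseudo-orbit that satisfies the hypotheses of Lemma \ref{l.franks}.

\emph{A short piece that carries the weakness.} Take $v\neq0$ with $\|\mathcal Lv\|\leq2\|v\|/K$. Let $\chi_j(k)=(1-|k/\lceil K\rceil-j|)_+$ for $j\in\Z$. We have $\frac12\leq\sum_j\chi_j^2\leq1$ and
$$\mathcal L(\chi_jv)_k=\chi_j(k)(\mathcal Lv)_k+(\chi_j(k)-\chi_j(k-1))Dg\,v_{k-1}.$$
Thus $\sum_j\|\mathcal L(\chi_jv)\|^2\leq CK^{-2}\sum_j\|\chi_jv\|^2$. So some $\psi=\chi_jv\neq0$ satisfies
\begin{equation}\label{e.psi}
\|\mathcal L\psi\|\leq C\|\psi\|/K .
\end{equation}
After a shift by a multiple of the period, $\psi$ is supported in an interval $(a,b)$ with integer endpoints, $a\geq1$ and $b-a\leq CK$. Fix a multiple $N>b$ of the period.

\emph{Erasing loops.} On $T_{p_k}M$ consider the quadratic form
$$Q_k(v)=\sum_{j\geq1}\|Dg^{-j}v^u\|^2-\sum_{j\geq0}\|Dg^jv^s\|^2 .$$
By \eqref{e.green} its norm is at most $K^2$. Also
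\begin{equation}\label{e.lyap}
Q_{k+1}(Dg\,v)-Q_k(v)=\|v^u\|^2+\|v^s\|^2\geq\tfrac12\|v\|^2 .
\end{equation}
The bundle of quadratic forms of norm at most one over $M$ is compact and has dimension $D$. Partition it into at most $CK^{804D}$ sets of diameter at most $K^{-804}$, and label each index $k$ by the set that contains $(p_k,K^{-2}Q_k)$.

Start from the cyclic list $0,\dots,N-1$. Whenever two remaining indices $i<j$ have the same label, and lie both in $[1,a)$ or both in $(b,N)$, delete the remaining indices of $[i,j)$. At every stage, if $k'$ follows $k$ in the list, then $k'$ and $k+1$ have the same label. When the process stops, the remaining points form a closed $CK^{-804}$-pseudo-orbit $(x_k)$ of length $T\leq K^{805D}$, with $x_0=p$. It contains $p_a,\dots,p_b$ as consecutive terms. We renumber the forms accordingly and read them in the charts.

\emph{The operators.} Equal labels mean that the forms differ by at most $CK^{-802}$. So \eqref{e.lyap} gives $Q_k(A_kv)-Q_{k-1}(v)\geq\|v\|^2/C$. Extend the $Q_k$ to Hermitian forms. If $c=Lv$ or $c=\wt Lv$, then for a constant $c_1>0$,
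\begin{align*}
Q_k(v_k)-Q_{k-1}(v_{k-1})&\geq2c_1\|v_{k-1}\|^2-CK^2\|c_k\|(\|v_{k-1}\|+\|c_k\|)\\
&\geq c_1\|v_{k-1}\|^2-CK^4\|c_k\|^2 .
\end{align*}
Take weights $\gamma_k>0$ with $|\gamma_k-\gamma_{k-1}|\leq c_2K^{-2}\gamma_k$, where $c_2$ is a small constant. Multiply by $\gamma_k$ and sum by parts. The left side is at most $\frac{c_1}2\sum\gamma_k\|v_{k-1}\|^2$, so
$$\sum_k\gamma_k\|v_{k-1}\|^2\leq CK^4\sum_k\gamma_k\|c_k\|^2 .$$
With $\gamma_k=1$ we see that $L$ and $\wt L$ are invertible and $\|\wt L^{-1}\|\leq CK^2$. The weights $\gamma_k=\exp(-c_2|k-l|/2K^2)$, where $|k-l|$ is the cyclic distance to an arbitrary index $l$, have sum at most $CK^2$. They give $|L^{-1}|\leq CK^3$. Lastly, \eqref{e.psi} gives $\|\wt L^{-1}\|\geq K/C$.

\emph{Conclusion.} Lemma \ref{l.franks} now provides a periodic point near $p$. Its derivative $A$ at the minimal period has a non-real eigenvalue $\zeta$ of modulus one. It remains to make $\zeta$ simple.

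The real and imaginary parts of an eigenvector $v$ are independent. Choose $v'$ close to $v$ whose real and imaginary parts span a symplectic plane. The pairs of real vectors given by $Av'$ and $\zeta v'$ are close and have the same symplectic area. The orbits of the symplectic group on independent pairs are the level sets of the area, which is a submersion. Hence $A'Av'=\zeta v'$ for some symplectic $A'$ close to $I$. The plane and its $\omega$-orthogonal are invariant under $A'A$, and a small rotation in the plane makes the eigenvalue simple. We finish with Remark \ref{r.lin}.
\end{proof}

\section{Creation of Periodic Orbits}

To use Proposition \ref{p.weak} we need periodic points, and we must create them without losing control of the $C^{1+\beta}$ norm.

\begin{proposition}\label{p.close}
Let $f\in\dw$ and let $U$ be open and non-empty. There are smooth Hamiltonian diffeomorphisms $h$, arbitrarily $C^{1+\beta}$-close to the identity, such that $h\circ f$ has a periodic point in $U$.
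\end{proposition}

This follows from two lemmas. The first closes pseudo-orbits that are short compared with their accuracy.

\begin{lemma}\label{l.short}
Suppose $\|g\|_{C^2}\leq B$, where $B\geq1$, and let $(x_k)$ be a closed $\sigma$-pseudo-orbit of length $T$. If $\vartheta=T^{17}B\sigma^{0.49}$ is small enough, there is a smooth Hamiltonian diffeomorphism $h$ with $\|h-\id\|_{C^{1+\beta}}\leq C\vartheta$ such that $h\circ g$ has a periodic point within $C\sqrt\sigma$ of $x_0$. The constants do not depend on $B$.
\end{lemma}

The second produces such pseudo-orbits. Take a chart inside $U$ in which $\omega$ is a constant multiple of the standard form and whose image contains the closure of $\Delta=[0,1)^d$. Normalize the invariant volume $m$ by $m(\Delta)=1$. In the next lemma constants may depend on this chart.

\begin{lemma}\label{l.random}
Let $1/\eps$ be a large integer, $\rho=\eps^{170}$ and $\sigma=\rho^{200d}$. Then one of the following holds.
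\begin{itemize}
\item[a)] $f$ has a closed $C\rho$-pseudo-orbit through $\Delta$ of length at most $\rho^{-1/40}$.
\item[b)] There is a smooth Hamiltonian diffeomorphism $h$, with $\|h-\id\|_{C^{1+s}}\leq C\eps\rho^{-s}$ for $0\leq s\leq1$, such that $h\circ f$ has a closed $C\sigma$-pseudo-orbit through $\Delta$ of length at most $\rho^{-3d}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p.close}]
In case (a), apply Lemma \ref{l.short} to $f$, with $\vartheta\leq C\|f\|_{C^2}\rho^{0.49-17/40}$. In case (b), apply it to $h\circ f$, with $\vartheta\leq C\|f\|_{C^2}\rho^{98d-51d-1}$. Both bounds tend to zero with $\eps$, and so does $\eps\rho^{-\beta}=\eps^{0.15}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.short}]
Put $R=\sqrt{\sigma/B}$. In \eqref{e.taylor} we have $|e(v)|\leq C\sigma$ for $|v|\leq R$. We may assume that $L$ is invertible, by replacing $A_0$ with a very close symplectic matrix and absorbing the difference in $e_0$. With a large constant $C_2$, set
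$$\tau=C_2T^8\sigma,\qquad\kappa=\frac{R}{3T\tau}=\frac1{3C_2T^9\sqrt{B\sigma}},\qquad\delta=\frac{\kappa\tau}{40T^5}=\frac{R}{120T^6}.$$
Note that $\kappa\geq T^8/(3C_2\vartheta)$.

By Lemma \ref{l.sym}, we may apply Lemma \ref{l.part} of the appendix to $WJ/\kappa$. We obtain a partition of the indices into classes. Let $\SC$ be the space of sequences that are constant on each class. As $J$ preserves $\SC$ and $|\cdot|$, the conclusions also hold for $W/\kappa$. After scaling, they give:
\begin{itemize}
\item a linear map $\SR$ with $\SR e-e\in\SC$, $|\SR e|\leq CT^3|e|$ and $|W\SR e|\leq C\kappa T^3|e|$;
\item a vector $u\in\SC$, with $|u|\leq4T\tau$ and $|Wu|\leq2R/3$, such that the points $x_k+(Wu)_k$ of different classes are at least $10\delta$ apart.
\end{itemize}
For $|v|\leq R$ let $\Xi(v)=L^{-1}(u+\SR e(v))$. If $C_2$ is large and then $\vartheta$ is small,
$$|\Xi(v)-Wu|\leq2T\tau+C\kappa T^3\sigma\leq\delta .$$
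So $\Xi$ maps the ball $|v|\leq R$ into itself and has a fixed point $v$. The points $y_k=x_k+v_k$ of different classes are at least $8\delta$ apart. Their jumps
$$c=Lv-e(v)=u+\SR e(v)-e(v)$$
belong to $\SC$, and $|c|\leq5T\tau\leq\delta$.

In each cluster consider the union of the open cubes $B(y_k,3\delta)$. A connected component $O$ has diameter at most $6T\delta$, and the points $y_k$ in it have a common jump $c_O$. Take $\chi_O$ compactly supported in $O$, equal to $1$ within $\delta$ of these points, with $|D^j\chi_O|\leq C\delta^{-j}$ for $j\leq3$. Pick $z_O\in O$ and put
$$H(z)=-\sum_O\chi_O(z)\langle Jc_O,z-z_O\rangle .$$
Then $J\nabla H=c_k$ at $y_k-c_k/2$. So the map $h$ generated by $H$ sends $g(y_{k-1})$ to $y_k$. Since $|D^jH|\leq CT|c|\delta^{1-j}$, Lemma \ref{l.gen} gives
$$\|h-\id\|_{C^{1+\beta}}\leq CT^7\kappa^{-1}\delta^{-\beta}\leq CT^{16+6\beta}B^{(1+\beta)/2}\sigma^{(1-\beta)/2}\leq C\vartheta.\qedhere$$
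\end{proof}

\begin{proof}[Proof of Lemma \ref{l.random}]
Assume that (a) fails. We choose $h$ at random and show that it spreads small cubes apart. The same $h$ acts at every iterate, but the failure of (a) supplies enough independence.

\emph{Step 1: the perturbation.} We use two kinds of local maps, at the points and cubes of $\Delta$ whose distance from $\partial\Delta$ is at least $20\rho$.

For $y\in\frac\rho{20}\Z^d$, let $\xi_y$ be uniform in $[0,\eps\rho]^d$. Cutting off a linear Hamiltonian, we get a map $t_y$ supported in $B(y,\rho/5)$ which is the translation by $\xi_y$ on $B(y,\rho/10)$.

Let $\mathsf b$ be the baker's map of $\R^d$ which, on each cube of the grid $\rho\Z^d$ rescaled to $[0,1)^d$, is
$$(z',z'')\mapsto\big(2z'-\lfloor2z'\rfloor,\ \tfrac12(z''+\lfloor2z'\rfloor)\big).$$
It is a volume preserving bijection with $2^n$ affine branches in each cube, all with linear part $A(z',z'')=(2z',z''/2)$. Each branch $\nu$ is the time-one map of a quadratic Hamiltonian. Cutting this off at scale $\rho$, we get a flow $\phi^t_\nu$, supported within $15\rho$ of the cube, such that $\phi^1_\nu$ equals the affine branch within $2\rho$ of the cube. Let $s_\nu$ be $\phi_\nu^\eps$ or the identity, with probability $1/2$ each.

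All choices are independent. Let $\mathsf T$ and $\mathsf S$ be the compositions, in fixed orders, of the $t_y$ and of the $s_\nu$. Define $h$ by $h^{-1}=\mathsf S\circ\mathsf T$.

Each factor $\psi$ satisfies $|D^j(\psi-\id)|\leq C\eps\rho^{1-j}$ for $j\leq2$, and a cube $B(b,\rho)$ meets at most $C$ of the sets in which the factors are supported. We call the corresponding random choices the \emph{variables near $b$}. While the factors are applied, $b$ moves by at most $C\eps\rho\leq\rho/100$. Thus $h^{-1}(b)$ depends only on the variables near $b$, and $h$ satisfies the bounds in (b).

\emph{Step 2: pairs of orbits.} Let $F$ be the first return map of $f$ to $\Delta$ and $\ell$ the return time, so $\int_\Delta\ell\,dm\leq m(M)$. The first return map of $h\circ f$ is $G=h\circ F$, with the same return time. Let $k=\lfloor\eps^{-2.1}\rfloor$, let $\Delta'$ be the set of points of $\Delta$ at distance at least $30\rho$ from $\partial\Delta$, and put
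$$Z=\{x\in\Delta:\ell(x)\leq4k\,m(M),\ F(x)\in\Delta'\},\qquad E=\bigcap_{0\leq j<k}G^{-j}Z .$$
Then $m(\Delta\setminus Z)\leq1/4k+60d\rho$, so $m(E)\geq1/2$ for every $h$.

Divide $\Delta$ into $N=\sigma^{-d}$ cubes $\Delta_i$ of side $\sigma$. Let $p_0(x,x')$ be $N$ if $x,x'$ lie in the same cube, and $0$ otherwise. Maps act diagonally on pairs. For $1\leq j\leq k$ define
$$q_j=(p_{j-1}\circ F^{-1})\,1_{F(Z)\times F(Z)},\qquad p_j=q_j\circ h^{-1}.$$
These functions take values in $[0,N]$, and their integrals in either variable are at most $1$. In $L^2(\Delta\times\Delta)$ we have $\|p_0\|^2=N$ and
\begin{equation}\label{e.pair}
\langle p_k,p_0\rangle=N^2\sum_{i,i'}m(E\cap\Delta_i\cap G^{-k}\Delta_{i'})^2 .
\end{equation}

\emph{Step 3: independence.} Write $b\to b'$ if there are $z_1,\dots,z_l\in Z$, with $1\leq l\leq k$, such that $|b-z_1|$, all the $|F(z_i)-z_{i+1}|$, and $|F(z_l)-b'|$ are at most $50\rho$. This relation is not random. Since (a) fails and $8k^2m(M)\leq\rho^{-1/40}$, we never have both $b\to b'$ and $b'\to b$. For the same reason neither holds when $|b-b'|\leq\rho$.

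The \emph{past} of $a$ is the sequence $b_1=F^{-1}a$, $b_{i+1}=F^{-1}h^{-1}b_i$, continued while its terms exist and lie in $Z$, up to index $k$. The value $q_j(a,a')$ is determined by the pasts of $a$ and $a'$. We claim:
\begin{equation}\label{e.ind}
\begin{gathered}
\text{if $b\not\to b'$ and $|a-b'|\leq\rho$, then the past of $a$}\\
\text{does not depend on the variables near $b$.}
\end{gathered}
\end{equation}
Indeed, suppose that a change of these variables alters the past, and let $i$ be the first index at which $h^{-1}b_i$ changes. Some variable is near both $b$ and $b_i$, so $|b-b_i|\leq50\rho$. Then the chain $b_i,\dots,b_1$ shows that $b\to b'$.

\emph{Step 4: distant pairs.} Put $\Gamma=(\eps\rho)^{-d}$. We claim that $\E p_j(b,b')\leq\Gamma$ if $j\geq1$ and $|b-b'|\geq\rho/2$. We may assume that $b\not\to b'$, and that $b$ is within $\rho$ of $\Delta'$, as otherwise $p_j(b,b')=0$. Take $y\in\frac\rho{20}\Z^d$ with $|y-b|\leq\rho/40$, and fix all the variables except $\xi_y$.

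The point $a'=h^{-1}b'$ does not depend on $\xi_y$. By \eqref{e.ind}, neither does the function $q_j(\cdot,a')$ on $B(b,\rho)$. On the other hand $h^{-1}b=\Phi(b_*+\xi_y)$, where the point $b_*$ and the volume preserving map $\Phi$ do not depend on $\xi_y$. So the law of $h^{-1}b$ has density at most $\Gamma$. The claim follows from $\int q_j(a,a')\,da\leq1$.

\emph{Step 5: close pairs.} Let $|b-b'|<\rho/2$. The pair $(h^{-1}b,h^{-1}b')$ depends only on the variables near $b$ or $b'$. By \eqref{e.ind}, the restriction of $q_j$ to $B(b,\rho)\times B(b',\rho)$ does not depend on them. Hence
$$\E p_j(b,b')=\E\big[(\E q_j)(h^{-1}b,h^{-1}b')\big].$$
Put $v_j=(\E p_j-\Gamma)_+$ and $w=(\E q_j-\Gamma)_+1_{\{|a-a'|\leq\rho\}}$. By Step 4 and convexity, $v_j\leq\E[w\circ\mathsf S\circ\mathsf T]$ everywhere. Since $\mathsf T$ and $F$ preserve volume, and $\mathsf T$ is independent of $\mathsf S$,
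\begin{equation}\label{e.rec}
\|v_j\|\leq\|\E[w\circ\mathsf S]\|,\qquad\|w\|\leq\|v_{j-1}\| .
\end{equation}

We estimate $\mathcal V=\|w\|^2-\|\E[w\circ\mathsf S]\|^2$, which is the integral of the variance of $w\circ\mathsf S$. At most $C$ branches can affect a given pair. With probability at least $1/C$ none of them is switched on, and with probability at least $1/C$ only a prescribed one is. Therefore $\sum_\nu\|w\circ\phi_\nu^\eps-w\|^2\leq C\mathcal V$. As $1/\eps$ is an integer, the triangle inequality gives
$$\sum_\nu\|w\circ\phi^1_\nu-w\|^2\leq C\eps^{-2}\mathcal V .$$

Consider the volume preserving bijection $\mathsf B(a,a+z)=(\mathsf b(a),\mathsf b(a)+Az)$. If $|z|>2\rho$, or if the grid cube of $a$ misses $\Delta'$, then both $w$ and $w\circ\mathsf B$ vanish at $(a,a+z)$. Otherwise $\mathsf B$ agrees there with $\phi_\nu^1$, where $\nu$ is the branch at $a$. So $\|w\circ\mathsf B-w\|^2\leq C\eps^{-2}\mathcal V$.

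Let $l=\lceil\log_2(4\sigma^{-3})\rceil$ and write $z=(z',z'')$. The function $w\circ\mathsf B^l$ vanishes where $|z'|\geq\sigma^3/2$, and $w\circ\mathsf B^{-l}$ vanishes where $|z''|\geq\sigma^3/2$. The remaining pairs contribute at most $N^2\sigma^{3d}=1/N$ to $\|w\|^2$. Thus
$$\|w\|^2\leq2l^2\|w\circ\mathsf B-w\|^2+1/N\leq\mathcal V/\gamma+1/N,\qquad\text{where }\gamma=\eps^2/(Cl^2).$$
With \eqref{e.rec} this yields $\|v_j\|^2\leq(1-\gamma)\|v_{j-1}\|^2+\gamma/N$.

\emph{Step 6: conclusion.} We have $\|v_0\|^2\leq N$ and $k\gamma\geq2\log N$. Hence $\|v_k\|^2\leq2/N$, and
$$\E\langle p_k,p_0\rangle\leq\Gamma+\|v_k\|\,\|p_0\|\leq2\Gamma .$$
Fix $h$ for which \eqref{e.pair} is at most $2\Gamma$. Apply Lemma \ref{l.cycle} of the appendix to $S=G^k$ and $\tau=\sum_{j<k}\ell\circ G^j$. Since $S(x)=(h\circ f)^{\tau(x)}(x)$, we obtain a closed $C\sigma$-pseudo-orbit of $h\circ f$ through $\Delta$. Its length is at most $C\Gamma^2k\leq\rho^{-3d}$.
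\end{proof}

\section{Proof of Theorem \ref{main}}

We use the following fact \cite{BV,X}: a $C^2$ volume preserving diffeomorphism of a closed connected manifold that has a hyperbolic set of positive volume is Anosov.

Suppose that the conclusion of the theorem fails for $f$ and $U$. Fix a closed ball $U'\subset U$ and a point $x\in U'$. Proposition \ref{p.close} gives Hamiltonian diffeomorphisms $h_j\to\id$ in $C^{1+\beta}$ and periodic points $p_j\to x$ of $g_j=h_j\circ f$.

By Remark \ref{r.lin} we may assume that the eigenvalues at $p_j$ are simple. None of them is then $\pm1$, because these have even multiplicity for a symplectic matrix. For large $j$ the point $p_j$ is not quasi-elliptic, so it is hyperbolic. The $g_j$ are eventually bounded in $C^{1+\beta}$ in terms of $f$ alone. So Proposition \ref{p.weak} gives a number $K_0$, independent of $x$, with $K(p_j)\leq K_0$ for large $j$.

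Let $\Lambda$ be the set of points whose $f$-orbit carries an invariant splitting $E^s\oplus E^u$ satisfying \eqref{e.green} at each of its points, with $g=f$ and $K=K_0$. That inequality bounds the projections onto $E^s$ and $E^u$, and it passes to limits of points and to $C^1$-limits of maps. Hence $\Lambda$ is compact and invariant, and it contains $U'$.

For $v\in E^s$, the sum $\Sigma(v)=\sum_{j\geq0}\|Df^jv\|^2$ lies between $\|v\|^2$ and $K_0^2\|v\|^2$. Therefore
$$\Sigma(Df\,v)=\Sigma(v)-\|v\|^2\leq(1-K_0^{-2})\,\Sigma(v),$$
and $E^s$ is uniformly contracted. The same argument for $f^{-1}$, with $K_0^2+1$ in place of $K_0^2$, applies to $E^u$. So $\Lambda$ is a hyperbolic set of positive volume, and $f$ is Anosov. This contradiction proves the theorem. \qed

\section{The Stability Conjecture in the symplectic scenario}

\begin{proof}[Proof of Corollary \ref{c.stab}]
Anosov diffeomorphisms form a $C^1$-open set and are $C^1$ structurally stable, so they have the other two properties. Let $f$ be non-Anosov. Theorem \ref{main} gives maps $g$ arbitrarily close to $f$ with a quasi-elliptic point $p$, of minimal period $\tau$. In particular $f\notin\gw$.

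By Remark \ref{r.lin} we may assume that $A=Dg^\tau(p)$ has a root of unity as an eigenvalue. In a chart centered at $p$, the symplectic germ $A\circ g^{-\tau}$ is tangent to the identity. Its graph is Lagrangian, so it is generated, as in Lemma \ref{l.gen}, by a $C^{r+1}$ function $H(z)=O(|z|^3)$. Cutting $H$ off at a small radius $\rho$, we get $h\in\dw$ with $\|h-\id\|_{C^{1+\alpha}}=O(\rho^{1-\alpha})$ and $(h\circ g)^\tau=A$ near $p$. Thus $f$ is approximated by maps with infinitely many periodic points of one period.

By Robinson's theorem \cite{R}, a $C^r$-dense set of symplectic diffeomorphisms has only finitely many periodic points of each period. Maps of these two kinds are not conjugate, so $f$ is not structurally stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.gen}]
Given $U$, consider the maps in $\mathcal D$ that are Anosov or have in $U$ a quasi-elliptic point with only simple eigenvalues. This set is open, since a simple eigenvalue of a symplectic matrix cannot leave the unit circle. It is dense by Theorem \ref{main} and Remark \ref{r.lin}. Intersect these sets over a countable basis of $M$.
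\end{proof}

\begin{proof}[Proof of Corollary \ref{c.ent}]
An Anosov map has positive metric entropy by Pesin's formula. Any other map is approximated by one with an elliptic point. By \cite{BT}, a $C^\infty$ area preserving surface diffeomorphism with a non-hyperbolic periodic point is a $C^\infty$-limit of area preserving diffeomorphisms with positive metric entropy.
\end{proof}

\section{Appendix}

We prove the two lemmas used in section 4. In the first, $V=(\R^d)^T$. Given a partition of the $T$ indices, $\SC\subset V$ is the space of sequences that are constant on its classes.

\begin{lemma}\label{l.part}
For every symmetric operator $G$ on $V$ there is a partition with the following properties.
\begin{itemize}
\item[a)] There is a linear map $\SR$ such that $\SR e-e\in\SC$ and $|\SR e|,|G\SR e|\leq9d^2T^3|e|$ for all $e\in V$.
\item[b)] For every $x\in V$ there is $u\in\SC$, with $|u|\leq4T$ and $|Gu|\leq2T$, such that $|(x+Gu)_i-(x+Gu)_j|\geq1/4T^5$ whenever $i$ and $j$ lie in different classes.
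\end{itemize}
\end{lemma}

\begin{proof}
Say that $u$ \emph{separates} $i$ and $j$ if $|u|\leq2$, $|Gu|\leq1$ and $|(Gu)_i-(Gu)_j|\geq1/2T^3$. We start from the partition with one class and refine it. We maintain a list of vectors of $\SC$ that separates all pairs from different classes, adding two vectors at each refinement.

Let $P$ be the orthogonal projection onto the current $\SC$. It averages over classes, so $|P|\leq1$. Choose $t\in[0,1]$ with $|t+1/\lambda|\geq1/2dT$ for each of the at most $dT$ non-zero eigenvalues $\lambda$ of $PGP$. Then $N=(I+tGP)^{-1}G$ exists and is symmetric, and
$$PNP=(I+tPGP)^{-1}PGP,\qquad\|PNP\|\leq2dT .$$
The map $\SR=I-tPN$ satisfies $\SR e-e\in\SC$ and $G\SR=N$. Let $\mu$ be the largest modulus of an entry of $N$. If $\mu\leq8dT^2$, then (a) holds and we stop.

Otherwise, let this entry be at coordinate $a$ of index $i_0$ and coordinate $b$ of index $j_0$. Let $X\ni i_0$ and $X'\ni j_0$ be the classes. Write $1_{S,a}\in V$ for the sequence equal to the $a$-th basis vector on $S$ and to zero elsewhere. For $S\subset X$ and $S'\subset X'$ put
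$$\Phi(S,S')=\pm\langle1_{S,a},N1_{S',b}\rangle,$$
with the sign that gives $\Phi(\{i_0\},\{j_0\})=\mu$. Choose $(S,S')$ maximizing
$$\Phi(S,S')+\frac{\mu}{4T^2}\big((\#S)^2+(\#S')^2\big).$$
The maximum exceeds $\mu$. The second term is at most $\mu/2$, and $|\Phi(X,X')|\leq2dT^2<\mu/4$. So $S$ and $S'$ are non-empty and $(S,S')\neq(X,X')$. Cutting the partition by $S$ and $S'$ therefore refines it strictly.

Let $i\in S$ and $j\in X\setminus S$. Neither removing $i$ from $S$ nor adding $j$ increases the maximized quantity. The sum of these two inequalities is
$$\Phi(\{i\},S')-\Phi(\{j\},S')\geq\mu/2T^2 .$$
The vector $u=\SR1_{S',b}/(\mu T)$ is constant on the new classes, and $Gu=N1_{S',b}/(\mu T)$. Hence $|Gu|\leq1$, $|u|\leq2$, and $u$ separates all such pairs. Since $N$ is symmetric, $\SR1_{S,a}/(\mu T)$ likewise separates $S'$ from $X'\setminus S'$. We add these two vectors to the list.

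The process stops after fewer than $T$ refinements, with a list of at most $2T$ vectors $u^l$. Let $u=\sum t_lu^l$, with independent $t_l$ uniform in $[0,1]$. For a given pair $i,j$, fix all the $t_l$ except the coefficient of a separating vector. The inequality in (b) then fails with probability at most $T^{-2}$. There are fewer than $T^2$ pairs, so some $u$ satisfies (b).
\end{proof}

The second lemma relies on a theorem of Chv\'atal and Szemer\'edi \cite{ChS}: a directed graph with at most $N$ vertices, each of out-degree at least $s\geq1$, has a directed cycle of length at most $2N/s$.

\begin{lemma}\label{l.cycle}
Let $S$ be an invertible measure preserving map of a probability space divided into cells $\Delta_1,\dots,\Delta_N$ of equal measure. Let $\tau>0$ have finite mean $\bar\tau$. Suppose that $m(E)\geq1/2$ and that the sets $E_{ij}=E\cap\Delta_i\cap S^{-1}\Delta_j$ satisfy $N^2\sum m(E_{ij})^2\leq\Gamma$. Then there is a cyclic sequence $(x_l)$ such that $S(x_l)$ and $x_{l+1}$ always lie in the same cell and $\sum_l\tau(x_l)\leq10^9\,\Gamma^2\bar\tau$.
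\end{lemma}

\begin{proof}
Discard the $E_{ij}$ of measure greater than $4\Gamma/N^2$. This removes measure at most $1/4$. Call $\bigcup_jE_{ij}$ a row and $\bigcup_iE_{ij}$ a column. As long as some non-empty row or column has measure less than $1/10N$, discard it. This removes at most $1/5$ more. We keep the name $E$ for what is left, which has positive measure, and consider only its non-empty rows and columns.

Let $S_E$ be the first return map to $E$, and let $\tau_E$ be the sum of $\tau$ along the orbit before the return. Then $\int_E\tau_E\,dm\leq\bar\tau$. From a row we make a random step: choose $x$ uniformly in the row, choose $x'$ uniformly in the column of $x$, and move to the row of $S_E(x')$. The law of $x'$ has density at most $400\Gamma$. So any given row is reached with probability at most $400\Gamma/N$.

Put $\Theta=128000\,\Gamma\bar\tau$. Call a step \emph{cheap} if $\tau_E(x),\tau_E(x')\leq\Theta$, and call a row \emph{bad} if the step from it fails to be cheap with probability greater than $1/4$. When the initial row is chosen in proportion to its measure, both $x$ and $x'$ are uniform in $E$. By Markov's inequality the bad rows have total measure at most $8\bar\tau/\Theta$. There are thus at most $N/(1600\Gamma)$ of them, and any step lands in a bad row with probability at most $1/4$.

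It follows that good rows exist, and that from each of them cheap steps lead to at least $N/(800\Gamma)$ good rows. So there is a cycle of at most $1600\Gamma$ cheap steps. Replace each step by the points $x,S(x'),\dots,S^{j-1}(x')$, where $j$ is the return time of $x'$. The sum of $\tau$ over these points is at most $2\Theta$, and the concatenation is the required sequence.
\end{proof}

\end{document}
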